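\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=2.2cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pu}{\mathbb P}
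\newcommand{\sat}{\mathcal F^{\mathrm{sat}}}
\newcommand{\ev}{\mathrm{ev}}

\title{The optimal length of a Lie $\infty$-algebroid\\ inducing a singular foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Laurent-Gengoux, Lavau and Strobl proved that a holomorphic or real analytic singular foliation on a manifold of dimension $n$ is locally induced by a Lie $(n+1)$-algebroid of finite rank. We show that a Lie $(n-1)$-algebroid of finite rank always suffices when $n\geq 2$. For smooth foliations with locally real analytic generators, this holds over every relatively compact open subset.

\smallskip\noindent
The new bound is optimal. For each $n\geq 3$ we give a polynomial singular foliation in dimension $n$ that is not induced near the origin by any Lie $(n-2)$-algebroid of finite rank, whether smooth, analytic or formal. In particular, there are singular foliations that are not the image of any Lie algebroid, even locally. This answers a question of Androulidakis and Zambon. Among analytic foliations, such examples exist exactly in dimensions three and higher.

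\medskip\noindent
\textbf{Keywords}: singular foliations, Lie algebroids, Lie $\infty$-algebroids, Lie--Rinehart algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

A singular foliation is a locally finitely generated module of vector fields that is stable under the Lie bracket. The most familiar examples, such as those defined by group actions or Poisson structures, are images of the anchor of a Lie algebroid. Androulidakis and Zambon \cite{AZ} observed that a foliation need not be of this form globally, because its number of local generators can be unbounded. They raised the question of whether it is always of this form \emph{locally}. This problem is discussed in \cite{LLS,LLR} and is still described as open in \cite{DHKQ}.

Laurent-Gengoux, Lavau and Strobl \cite{LLS} obtained a positive answer after replacing Lie algebroids by Lie $k$-algebroids. These are complexes $E_{-k}\to\dots\to E_{-1}\to TM$ of vector bundles with brackets that satisfy the Jacobi identity up to coherent homotopy; the case $k=1$ is that of Lie algebroids. For an analytic foliation in dimension $n$, their existence theorem provides such a structure locally with $k\leq n+1$. This leaves a gap between $1$ and $n+1$. How small can $k$ be made, if the bundles are allowed to have arbitrary finite ranks?

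We prove that the answer is $n-1$ for every $n\geq2$. Thus analytic foliations on surfaces always come locally from Lie algebroids. In dimension three this fails. The vector fields
\begin{equation}\label{eq:three}
\big((1+z)x+y\big)\partial_x+y\,\partial_y,\qquad x\,\partial_z,\quad y\,\partial_z,\qquad q\,\partial_x,\quad q\,\partial_y\quad (q=x^2,\,xy,\,y^2)
\end{equation}
generate a singular foliation on $\R^3$ which is not the image of a Lie algebroid on any neighborhood of the origin.

Neither bound can be read off from a resolution of the foliation. A resolution may need $n$ terms, so for the upper bound we first enlarge the isotropy: we write the foliation as a quotient of a Lie--Rinehart algebra of depth at least two, and resolve that algebra. The lower bound must survive every such enlargement, and it comes from symmetries. Any Lie $k$-algebroid inducing our example has an infinitesimal symmetry with a pole along $z=0$, whereas for $k\leq n-2$ a pole of this kind is impossible.

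Section \ref{sec:main} states the results. Section \ref{sec:existence} contains the construction, and Section \ref{sec:optimality} proves its optimality.

\subsection*{Relation to other work}

The closest earlier result is the existence theorem of \cite{LLS}, recalled below as Theorem \ref{thm:LLS}. Its bound $n+1$ can be lowered to $n$ by the syzygy theorem alone, and the bound $n$ is stated in Lavau's thesis \cite{Lavau}. Laurent-Gengoux and Louis \cite{LL} extended the construction to arbitrary Lie--Rinehart algebras, allowing infinite ranks and lengths. We use their theorem in Section \ref{sec:existence}. Homotopy-theoretic treatments are given in \cite{FJ,Nuiten}.

On the local question of Androulidakis and Zambon, the strongest negative result I know is also in \cite{LLS}: a foliation with $r$ generators need not come from a Lie algebroid of rank exactly $r$. That obstruction says nothing about larger ranks. In the positive direction, Davis, Hung, Ko and Qi \cite{DHKQ} recently found Lie algebroids for the foliations of vector fields vanishing to a given order at a point.

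Section \ref{sec:optimality} adapts four classical devices: the Jordan decomposition of formal vector fields, Chevalley's replicas of a linear operator \cite{Chevalley}, the de Rham--Saito division lemma \cite{Saito}, and the reduction of pole order familiar from de Rham cohomology \cite{Griffiths}. The versions needed here are proved in the text.

\section{Main results}\label{sec:main}

Manifolds are connected, and are smooth, real analytic or complex. Accordingly, $\K$ is $\R$ or $\C$, dimensions are taken over $\K$, and $\cO$ is the sheaf of functions. A \emph{singular foliation} is a locally finitely generated sheaf of $\cO$-modules of vector fields that is closed under the bracket. Following \cite{LLS}, a smooth singular foliation is \emph{locally real analytic} if every point has a chart in which it has real analytic generators.

\begin{definition}
A \emph{Lie $k$-algebroid} over $M$ is a graded vector bundle $E=E_{-1}\oplus\dots\oplus E_{-k}$ of finite rank, together with a derivation $Q$ of degree $+1$ of $\cE=\Gamma(\mathrm{Sym}\,E^*)$ such that $Q^2=0$. Here $E_{-i}^*$ has degree $i$, the symmetric algebra is graded, and some of the $E_{-i}$ may be zero. The \emph{anchor} $\rho\colon E_{-1}\to TM$ is given by $\rho(a)f=\langle Qf,a\rangle$. We say that $(E,Q)$ \emph{induces} $\cF$ if $\cF$ is the image sheaf of $\rho$.
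\end{definition}

Equivalently, the sections of $E$ carry graded symmetric brackets $\ell_s$, $s\geq1$, of degree $+1$ that satisfy the higher Jacobi identities. They are $\cO$-multilinear, except that $\ell_2$ obeys the Leibniz rule with respect to $\rho$; see \cite[Section 3.4]{LLS}. A Lie $k$-algebroid is \emph{universal} for $\cF$ if $(\Gamma(E),\ell_1,\rho)$ is a resolution of $\cF$. The statement we improve is the following part of the existence theorem of \cite{LLS}.

\begin{theorem}[{\cite[Section 2]{LLS}}]\label{thm:LLS}
Let $n=\dim M$. A holomorphic or real analytic singular foliation on $M$ has a universal Lie $(n+1)$-algebroid near each point. A locally real analytic singular foliation has one over each relatively compact open subset.
\end{theorem}

Here is our first main result.

\begin{theorem}\label{thm:existence}
Let $\cF$ be a singular foliation on a manifold $M$ of dimension $n\geq 2$.
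\begin{enumerate}
\item If $\cF$ is holomorphic or real analytic, it is induced by a Lie $(n-1)$-algebroid in a neighborhood of each point.
\item If $\cF$ is smooth and locally real analytic, it is induced by a smooth Lie $(n-1)$-algebroid over each relatively compact open subset of $M$.
\end{enumerate}
\end{theorem}

\begin{remark}
The algebroid in Theorem \ref{thm:existence} cannot always be universal for $\cF$. For instance, the minimal resolution of the vector fields vanishing at a point is a sum of Koszul complexes and has $n$ terms.
\end{remark}

For the second result, let $n\geq 3$ and $c=n-1$. We use coordinates $(z,y_1,\dots,y_c)$ on $\K^n$ and write $\partial_i=\partial/\partial y_i$.

\begin{definition}\label{def:Fn}
We denote by $\cF_n$ the $\cO$-module generated by the vector fields
\begin{equation}\label{eq:generators}
X=\sum_{i=1}^c y_i\partial_i+(zy_1+y_2)\,\partial_1,\qquad y_i\,\partial_z,\qquad y_iy_j\,\partial_l\qquad(1\leq i,j,l\leq c).
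\end{equation}
\end{definition}

For $n=3$ these are the vector fields \eqref{eq:three}.

\begin{theorem}\label{thm:optimal}
Let $n\geq3$. In each of the smooth, real analytic and holomorphic settings:
\begin{enumerate}
\item $\cF_n$ is a singular foliation, and it has a universal Lie $(n-1)$-algebroid near the origin.
\item If $k\leq n-2$, no Lie $k$-algebroid induces $\cF_n$ on a neighborhood of the origin. This remains true for Lie $k$-algebroids with formal power series coefficients.
\end{enumerate}
\end{theorem}

Since analytic foliations in dimension one are locally free, the two theorems have the following consequences.

\begin{corollary}
\begin{enumerate}
\item In every dimension $n\geq3$ there is a smooth singular foliation, with polynomial generators, that is not locally the image of any Lie algebroid.
\item Every holomorphic, real analytic or locally real analytic singular foliation in dimension at most two is locally the image of a Lie algebroid.
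\item For $n\geq2$, and for each of these three classes, the least $k$ such that all its foliations in dimension $n$ are locally induced by Lie $k$-algebroids is $k=n-1$.
\item For every $k\geq1$, some singular foliation is locally induced by Lie $(k+1)$-algebroids but not by Lie $k$-algebroids.
\end{enumerate}
\end{corollary}

We make no claim about smooth foliations in dimensions one and two that are not locally real analytic.

\section{A Lie $(n-1)$-algebroid inducing a singular foliation}\label{sec:existence}

\subsection{From Lie--Rinehart algebras to Lie $k$-algebroids}

In this subsection $\cO$ is any commutative $\K$-algebra. A \emph{Lie--Rinehart algebra} over $\cO$ is an $\cO$-module $L$ with a Lie bracket and an $\cO$-linear Lie morphism $\rho\colon L\to\mathrm{Der}(\cO)$ satisfying the Leibniz rule. Lie $\infty$-algebroids over $\cO$ are defined by brackets $\ell_s$ and an anchor as above, on a sequence of projective modules $E_{-1},E_{-2},\dots$ We use the following result.

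\begin{theorem}[{\cite[Theorem 2.1]{LL}}]\label{thm:LL}
Let $\cdots\to E_{-2}\to E_{-1}\xrightarrow{\pi}L\to0$ be a resolution of a Lie--Rinehart algebra by free $\cO$-modules. Then $E$ carries a Lie $\infty$-algebroid structure whose bracket $\ell_1$ is the differential of the resolution and whose anchor is $\rho\circ\pi$.
\end{theorem}

\begin{lemma}\label{lem:truncate}
Let $0\to E_{-k}\to\dots\to E_{-1}\xrightarrow{\pi} L\to0$ be a resolution of a Lie--Rinehart algebra by finitely generated modules, with $E_{-k}$ projective and the other terms free. Then $E$ carries a Lie $k$-algebroid structure with anchor $\rho\circ\pi$.
\end{lemma}

\begin{proof}
Replace $E_{-k}$ by a free resolution of it. This gives a free resolution $E'$ of $L$, to which Theorem \ref{thm:LL} applies. We have $E=E'/J$, where
\[
J=\ell_1(E'_{-k-1})\oplus\bigoplus_{i>k}E'_{-i}.
\]
The anchor vanishes on $J$, and $\ell_1(J)\subset J$. For $s\geq2$, a bracket $\ell_s$ with an argument in $J$ has degree less than $-k$, unless it is of the form $\ell_2(\ell_1e,a)$ with $e\in E'_{-k-1}$ and $a\in E'_{-1}$. In that case it equals $\pm\ell_1\ell_2(e,a)\in J$, because $\ell_1a=0$. Hence the structure descends to $E$.
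\end{proof}

\subsection{The saturation of a singular foliation}\label{sec:saturation}

In Sections \ref{sec:saturation} and \ref{sec:cover}, $\cO$ is the ring of convergent power series in $n\geq2$ variables, $\fm$ is its maximal ideal, and $T\simeq\cO^n$ is the module of germs of vector fields. We fix a submodule $\cF\subset T$ closed under the bracket.

A finitely generated module $N$ has depth at least $d$ if $\mathrm{Ext}^i_{\cO}(\K,N)=0$ for $i<d$. We need two standard facts.
\begin{itemize}
\item[(D1)] The kernel of a map from a module of depth $\geq2$ to a module of depth $\geq1$ has depth $\geq2$. Indeed, the image has depth $\geq1$, and one applies the long exact sequence of $\mathrm{Ext}$.
\item[(D2)] A module of depth $\geq2$ has a resolution by at most $n-1$ finitely generated free modules. This is the Auslander--Buchsbaum formula for the regular local ring $\cO$ \cite[Chapter 19]{Eisenbud}.
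\end{itemize}
The \emph{saturation} of $\cF$ at the origin is
\[
\sat=\{v\in T:\ \fm^sv\subset\cF\text{ for some }s\}.
\]
Since it is finitely generated, a single $s$ satisfies $\fm^s\sat\subset\cF$.

\begin{lemma}\label{lem:sat}
\begin{enumerate}
\item $\sat$ is closed under the bracket and has depth at least two.
\item There is an integer $N\geq1$ such that $\sat\cap\fm^NT\subset\cF$.
\item If $\cF\neq\sat$, then $\cF\subset\fm T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v,w\in\sat$ and $f,g\in\fm^s$, we have
\[
fg[v,w]=[fv,gw]-v(g)\,fw+w(f)\,gv\in\cF.
\]
Thus $[v,w]\in\sat$. By construction, no nonzero element of $T/\sat$ is killed by $\fm$. Applying (D1) to $T\to T/\sat$ proves the first item.

By the Artin--Rees lemma, $\sat\cap\fm^NT\subset\fm^s\sat$ for large $N$. This proves the second item.

For the third, let $J$ be the annihilator of $\sat/\cF$. It is a proper ideal containing $\fm^s$. It is stable under every $v\in\cF$, since $v(f)w=[v,fw]-f[v,w]\in\cF$ for $f\in J$ and $w\in\sat$. If $v(0)\neq0$, there is a coordinate $x$ such that $v(x)$ is a unit. Take the least $j\geq1$ with $x^j\in J$. Then $jx^{j-1}v(x)\in J$, a contradiction.
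\end{proof}

\subsection{Covering a foliation by a Lie--Rinehart algebra of depth two}\label{sec:cover}

\begin{proposition}\label{prop:cover}
There is a finitely generated Lie--Rinehart algebra $L$ over $\cO$, of depth at least two, whose anchor has image $\cF$.
\end{proposition}

By Lemma \ref{lem:sat}, $\cF$ is cut out of $\sat$ by a condition on finite jets. The idea is to express this condition as the solvability of a linear equation with values in a free module.

\begin{proof}
If $\cF=\sat$, take $L=\cF$. Otherwise $\cF\subset\fm T$. Choose $N$ as in Lemma \ref{lem:sat}, put $B=\cO/\fm^N$, and write $\bar f\in B$ for the class of $f\in\cO$. Every $v\in\cF$ induces a derivation $\bar v$ of $B$. The space
\[
\fh=\{\bar v: v\in\cF\}\subset\mathrm{Der}_{\K}(B)
\]
is a finite-dimensional Lie algebra over $\K$, and it is also a $B$-submodule of $\mathrm{Der}_{\K}(B)$.

Consider the free $\cO$-module $W=\cO\otimes_{\K}B$ and the $\cO$-linear map
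\[
\ev\colon W\to B,\qquad f\otimes b\mapsto\bar fb.
\]
Choose any $\cO$-linear map $\varphi\colon\cO^r\to W$ whose image is $\ker(\ev)$. The module
\[
G=\sat\oplus\big(\cO\otimes_{\K}(\fh\times\mathfrak{gl}_r)\big)
\]
is a Lie--Rinehart algebra, with anchor the first projection and bracket
\[
[(v,\alpha),(w,\beta)]=\big([v,w],\ v(\beta)-w(\alpha)+[\alpha,\beta]\big).
\]
Here vector fields act on the factor $\cO$, and the last bracket is $\cO$-bilinear. We write its elements as $(v,h,u)$, with $h\in\cO\otimes\fh$ and $u\in\cO\otimes\mathfrak{gl}_r$. Such an element acts on $W$ by $v+h$ and on $\cO^r$ by $v+u$, and both actions take brackets to commutators. Set
\begin{equation}\label{eq:Psi}
\Psi(v,h,u)=(v+h)\circ\varphi-\varphi\circ(v+u)=v(\varphi)+h\varphi-\varphi u,\qquad L=\ker\Psi.
\end{equation}
The first expression shows that $L$ is closed under the bracket. The second shows that $\Psi$ is an $\cO$-linear map from $G$ to the free module $\mathrm{Hom}_{\cO}(\cO^r,W)$. By Lemma \ref{lem:sat} and (D1), $L$ is a finitely generated Lie--Rinehart algebra of depth at least two. It remains to compute the image of its anchor.

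Let $(v,h,u)\in L$, with $h=\sum f_i\otimes h_i$. Then $v+h$ preserves $\mathrm{im}\,\varphi=\ker(\ev)$. For $f\in\cO$, apply $\ev\circ(v+h)$ to the element $f\otimes1-1\otimes\bar f$ of $\ker(\ev)$. Since $h_i(1)=0$, we obtain
\[
\overline{v(f)}=\sum_i\bar f_i\,h_i(\bar f).
\]
As $\fh$ is a $B$-module, $\sum\bar f_ih_i=\bar w$ for some $w\in\cF$. Therefore $v-w\in\sat\cap\fm^NT\subset\cF$, and so $v\in\cF$.

Conversely, let $v\in\cF$ and put $h=1\otimes\bar v$. Then $\ev\circ(v+h)=\bar v\circ\ev$, so $v+h$ preserves $\mathrm{im}\,\varphi$. The $\cO$-linear map $\Psi(v,h,0)$ thus takes values in $\mathrm{im}\,\varphi$. Since $\cO^r$ is free, this map equals $\varphi u$ for some $u$. Then $(v,h,u)\in L$.
\end{proof}

\begin{example}
For $\cF=\fm T$ we can take $N=1$, $B=\K$, $\fh=0$ and $\varphi=(x_1,\dots,x_n)$. The equation $\Psi=0$ determines $v$ from $u$, and $L$ is the action Lie algebroid of $\mathfrak{gl}_n$.
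\end{example}

\subsection{Proof of Theorem \ref{thm:existence} about existence}

\begin{proof}[Proof of item 1]
Apply Proposition \ref{prop:cover} to the stalk of $\cF$ at a point $p$. By (D2) and Lemma \ref{lem:truncate}, there is a Lie $(n-1)$-algebroid on finitely generated free $\cO_p$-modules whose anchor has image $\cF_p$. It is given by finitely many germs of structure functions subject to finitely many equations, so it is defined on a neighborhood of $p$. The image of its anchor and $\cF$ are locally finitely generated and have the same stalk at $p$. Hence they agree near $p$.
\end{proof}

\begin{proof}[Proof of item 2]
We use Malgrange's theorem that the ring of smooth germs is faithfully flat over the ring of real analytic germs \cite[Chapter VI]{Malgrange}. It implies that the analytic module spanned by analytic generators of $\cF$ is closed under the bracket. It also implies that exact sequences of coherent analytic sheaves remain exact after tensoring with $C^\infty$.

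Say that a sheaf of $C^\infty$-modules has \emph{local length at most $l$} if, near each point, it has a resolution by at most $l$ vector bundles. Let $U\subset M$ be a relatively compact open subset. After enlarging it, we may assume that it is connected.

\emph{Step 1: saturation at finitely many points.} For $p\in M$, take the saturation of the analytic stalk in an analytic chart centered at $p$. By coherence, this module and a resolution given by (D2) extend to a neighborhood $V_p$. If $V_p$ is small, the smooth span of the saturation is closed under the bracket, has local length at most $n-1$, and equals $\cF$ on $V_p\setminus\{p\}$.

Cover $\overline U$ by finitely many $V_p$ and replace $M$ by their union. Let $\Sigma$ be the finite set of those centers at which the saturation differs from the stalk of $\cF$. Let $\cG$ be the foliation that equals $\cF$ off $\Sigma$ and equals the smooth span of the saturation near each $p\in\Sigma$. It has local length at most $n-1$.

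\emph{Step 2: a global version of $L$.} For $p\in\Sigma$, take $B_p$, $\fh_p$ and $\varphi$ as in the proof of Proposition \ref{prop:cover}. The cokernel of $\varphi$ is killed by a power of $\fm$, so $\varphi$ is a surjective bundle map on a punctured neighborhood of $p$. Let $\chi$ be a cutoff function that equals $1$ near $p$ and has sufficiently small support. Then
\[
\varphi_p=\big(\chi\varphi,\ (1-\chi)\,\mathrm{id}\big)\colon\ M\times(\R^r\oplus B_p)\longrightarrow M\times B_p
\]
is a smooth bundle map, surjective off $p$. Its germ at $p$ is $(\varphi,0)$, which is again an admissible analytic choice in Proposition \ref{prop:cover}.

Let $\cL$ be the sheaf of tuples $\big(v,(h_p,u_p)_{p\in\Sigma}\big)$ in which $v$ is a section of $\cG$, the functions $h_p$ and $u_p$ take values in $\fh_p$ and $\mathfrak{gl}(\R^r\oplus B_p)$, and
\[
v(\varphi_p)+h_p\varphi_p-\varphi_pu_p=0\qquad\text{for all }p\in\Sigma.
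\]
As in \eqref{eq:Psi}, this is a sheaf of Lie--Rinehart algebras. Where $\varphi_p$ is surjective, so is the bundle map $u_p\mapsto\varphi_pu_p$. There the equation indexed by $p$ imposes no condition on $v$, and the pair $(h_p,u_p)$ contributes only a locally free direct summand.

Hence, near a point outside $\Sigma$, the sheaf $\cL$ is the direct sum of $\cF$ and a free sheaf. Near $p\in\Sigma$ it is, by flatness, the direct sum of a free sheaf and the smooth extension of the module $L$ of Proposition \ref{prop:cover}. It follows that $\cL$ has local length at most $n-1$ and that its anchor has image $\cF$.

\emph{Step 3: a global resolution.} By a partition of unity, a locally finitely generated sheaf of $C^\infty$-modules is a quotient of a trivial bundle over any relatively compact open subset. If the sheaf has local length at most $l\geq2$, Schanuel's lemma shows that the kernel has local length at most $l-1$. Apply this $n-2$ times, on shrinking neighborhoods of $\overline U$. We obtain a resolution of $\cL|_U$ by $n-1$ vector bundles, all trivial except possibly the last.

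Sheaves of $C^\infty$-modules are fine, so the sequence of sections over $U$ is exact. Sections of a vector bundle form a finitely generated projective $C^\infty(U)$-module. Lemma \ref{lem:truncate}, applied to $\cL(U)$, now gives the required Lie $(n-1)$-algebroid.
\end{proof}

\section{Singular foliations induced by no Lie $(n-2)$-algebroid}\label{sec:optimality}

Throughout this section, $c=n-1\geq2$ and $I$ is the ideal generated by $y_1,\dots,y_c$.

\subsection{The foliations $\cF_n$}

\begin{lemma}\label{lem:Fn}
The module $\cF_n$ is closed under the bracket. Its analytic stalk at the origin has depth at least two.
\end{lemma}

\begin{proof}
The fields $y_i\partial_z$ and $y_iy_j\partial_l$ generate the module
\[
\cN=\{v:\ v(\cO)\subset I,\ v(I)\subset I^2\}.
\]
A vector field $u$ that preserves $I$ also preserves $I^2$, and therefore satisfies $[u,\cN]\subset\cN$. All elements of $\cF_n=\cO X+\cN$ preserve $I$, and $[\cO X,\cO X]\subset\cO X$. This proves the first claim.

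Over the ring of convergent series in $z$, the module $T/\cN$ is free on the classes of $\partial_z$, $\partial_i$ and $y_j\partial_i$. Since $IX\subset\cN$, the submodule $\cF_n/\cN$ is spanned over this ring by $X$. The coefficient of $y_2\partial_2$ in $X$ is $1$, so $T/\cF_n$ is again free over this ring. In particular, $z$ is not a zero divisor on $T/\cF_n$, and (D1) applies to $T\to T/\cF_n$.
\end{proof}

\subsection{Formal Lie $k$-algebroids and their symmetries}

From now on,
\[
R=\C[[z,y_1,\dots,y_c]],\qquad \fm=(z)+I,
\]
$T$ is the module of formal vector fields, and $\cF\subset T$ is the $R$-span of \eqref{eq:generators}.

Suppose that a Lie $k$-algebroid induces $\cF_n$ near the origin. Trivialize its bundles, take Taylor series, and complexify if necessary. We obtain a graded algebra
\[
\cE=\bigoplus_{j\geq0}\cE_j=R\otimes\mathrm{Sym}(V_1\oplus\dots\oplus V_k),
\]
where $V_j$ is finite-dimensional and has degree $j$, together with a derivation $Q$ of degree $1$ such that $Q^2=0$. The anchor $\rho\colon\mathrm{Hom}_R(\cE_1,R)\to T$, given by $\rho(a)f=a(Qf)$, has image $\cF$. These data are what we mean by a formal Lie $k$-algebroid inducing $\cF_n$, and we fix them for the rest of the paper.

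Let $\fX=\bigoplus_j\fX_j$ be the graded Lie algebra of $\fm$-adically continuous $\C$-linear derivations of $\cE$. It is a free $\cE$-module. A basis consists of the partial derivatives along the coordinates and along the generators, and these have degrees between $-k$ and $0$. The elements of $\fX[1/z]$ act as derivations of $\cE[1/z]$.

The \emph{symbol} $\sigma(D)\in T[1/z]$ of $D\in\fX_0[1/z]$ is its restriction to $R$. An element $Y\in\fX_{-1}$ vanishes on $R$ and restricts to an $R$-linear map $a\colon\cE_1\to R$. Every such $a$ arises in this way, and $\sigma([Q,Y])=\rho(a)$. The same holds after inverting $z$. Consequently,
\begin{equation}\label{eq:inner}
\sigma\big([Q,\fX_{-1}]\big)=\cF,\qquad\sigma\big([Q,\fX_{-1}[1/z]]\big)=\cF[1/z].
\end{equation}

\begin{definition}
A \emph{meromorphic symmetry} is an element $\Delta\in\fX_0[1/z]$ such that $[Q,\Delta]=0$.
\end{definition}

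Finally, we put $\theta=Q(z)\in\cE_1$, so that $Q(f)=f'\theta$ for $f\in\C((z))$.

\subsection{Removing the poles of a symmetry}

The next lemma is the only place where the length of the algebroid matters.

\begin{lemma}\label{lem:division}
Assume $k<c$. If $D\in\fX_0$ satisfies $\theta D\in z\fX_1$, then $D=\theta Y+zD'$ for some $Y\in\fX_{-1}$ and $D'\in\fX_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:generators}, the map $a\mapsto a(\theta)=\rho(a)z$ from $\mathrm{Hom}_R(\cE_1,R)$ to $R$ has image $I$. Choose $a_1,\dots,a_c$ with $a_i(\theta)=y_i$. They are independent modulo $\fm$, because the $y_i$ are independent in $I/\fm I$. Complete them to a basis, and subtract combinations of $a_1,\dots,a_c$ from the other basis elements so that those vanish on $\theta$. In the dual basis $(\eta_i)$ of $\cE_1$, we then have
\[
\theta=y_1\eta_1+\dots+y_c\eta_c.
\]
Multiplication by $\theta$ on $\Lambda=(R/zR)\otimes\bigwedge(\eta_1,\dots,\eta_c)$ is the Koszul complex of the regular sequence $y_1,\dots,y_c$ in $R/zR$. It is exact in all degrees less than $c$ \cite[Chapter 17]{Eisenbud}.

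The algebra $\cE/z\cE$ is free over $\Lambda$ on homogeneous elements of degree $\geq0$. Hence $\fX/z\fX$ is free over $\Lambda$ on homogeneous elements of degree $\geq-k$. Multiplication by $\theta$ on $\fX/z\fX$ is therefore exact in all degrees less than $c-k$, and in particular in degree $0$.
\end{proof}

\begin{proposition}\label{prop:nopole}
If $k<c$, the symbol of every meromorphic symmetry lies in $T+\cF[1/z]$.
\end{proposition}

\begin{proof}
Write the symmetry as $\Delta=z^{-m}D$ with $D\in\fX_0$. We argue by induction on $m$, the case $m=0$ being trivial. For $m\geq1$, the equation $[Q,\Delta]=0$ reads
\[
m\,\theta D=z\,[Q,D].
\]
By Lemma \ref{lem:division}, $D=\theta Y+zD'$. If $m=1$, then $\sigma(\Delta)=\sigma(D')\in T$, because $Y$ vanishes on $R$. If $m\geq2$, then
\[
\Delta+\tfrac1{m-1}\big[Q,z^{1-m}Y\big]=z^{1-m}\Big(D'+\tfrac1{m-1}[Q,Y]\Big).
\]
This is a meromorphic symmetry, since $Q^2=0$, and the induction hypothesis applies to it. By \eqref{eq:inner}, its symbol differs from $\sigma(\Delta)$ by an element of $\cF[1/z]$.
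\end{proof}

\subsection{Construction of a symmetry with a pole}

\begin{proposition}\label{prop:pole}
For any $k$, there is a meromorphic symmetry with symbol $\big(y_1+y_2/z\big)\partial_1$.
\end{proposition}

By \eqref{eq:inner}, we can choose $D\in\fX_0$ such that
\[
[Q,D]=0,\qquad\sigma(D)=X.
\]
Since $X(z)=0$, the derivation $D$ is $\C[[z]]$-linear and $D\theta=QDz=0$. The symmetry will be built from the eigenspaces of $D$ over an algebraic closure of $\C((z))$. The following lemma reduces this to finite-dimensional linear algebra.

\begin{lemma}\label{lem:weights}
There are homogeneous free generators $\xi_\alpha$ of $\cE$ over $R$ such that the subalgebra $\cB=\C[[z]][y,\xi]$ of polynomials in the $y_i$ and the $\xi_\alpha$ has the following properties.
\begin{enumerate}
\item It is stable under $Q$.
\item In each degree, it is a direct sum of $D$-stable free $\C[[z]]$-modules of finite rank.
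\end{enumerate}
\end{lemma}

\begin{proof}
Since $X(\fm)\subset\fm$, the derivation $D$ acts on the finite-dimensional complex vector spaces $\cE_j/\fm^s\cE_j$. The semisimple parts of these actions are compatible as $s$ varies, and so are their spectral projectors. In the limit they define a continuous operator $S$ on $\cE$ that commutes with $D$, together with projectors onto the eigenspaces of $S$.

A product of generalized eigenvectors of a derivation is a generalized eigenvector for the sum of the eigenvalues. Hence $S$ is a derivation. Moreover, $Q$ induces linear maps $\cE_j/\fm^{s+1}\cE_j\to\cE_{j+1}/\fm^s\cE_{j+1}$ that intertwine $D$, and therefore also its semisimple part. Thus $[Q,S]=0$.

In \eqref{eq:generators}, the field $(zy_1+y_2)\partial_1$ commutes with $\sum y_i\partial_i$. Its linear part is nilpotent, so it acts nilpotently on every $R/\fm^s$. It follows that $Sz=0$ and $Sy_i=y_i$.

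For $1\leq j\leq k$, the operator $S$ is diagonalizable on
\[
\cE_j\Big/\Big(\fm\cE_j+\sum_{0<i<j}\cE_i\cE_{j-i}\Big)\simeq V_j.
\]
Using the spectral projectors, lift an eigenbasis of each of these quotients to elements $\xi_\alpha\in\cE$ with $S\xi_\alpha=\lambda_\alpha\xi_\alpha$, where $\lambda_\alpha\in\C$. The map from the free graded commutative $R$-algebra on the $\xi_\alpha$ to $\cE$ is surjective, by Nakayama's lemma and induction on the degree. In each degree it maps between free modules of the same finite rank, so it is bijective.

A monomial $y^\beta\xi^\gamma$ is an eigenvector of $S$ with eigenvalue $|\beta|+\sum\gamma_\alpha\lambda_\alpha$. Only finitely many $\xi^\gamma$ have a given degree $j$, and for each of them the eigenvalue determines $|\beta|$. Each eigenspace of $S$ in $\cE_j$ is therefore a free $\C[[z]]$-module on finitely many monomials. The direct sum of all these eigenspaces is $\cB$. Both claims follow, because $Q$ and $D$ commute with $S$.
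\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pole}]
Let $\Pu=\bigcup_{e\geq1}\C((z^{1/e}))$ be the field of Puiseux series, which is an algebraic closure of $\C((z))$. Put $\overline\cB=\Pu\otimes_{\C[[z]]}\cB$. Extend $D$ to $\overline\cB$ linearly over $\Pu$, and extend $Q$ by
\[
Q(\mu\otimes b)=\mu'\otimes\theta b+\mu\otimes Qb,\qquad\mu'=d\mu/dz.
\]
These extensions are derivations, and they commute because $D\theta=0$. By Lemma \ref{lem:weights}, $\overline\cB$ is the direct sum of the generalized eigenspaces $\overline\cB^{\,\mu}$ of $D$, for $\mu\in\Pu$. We claim that
\begin{equation}\label{eq:grading}
\overline\cB^{\,\mu}\cdot\overline\cB^{\,\nu}\subset\overline\cB^{\,\mu+\nu},\qquad Q\big(\overline\cB^{\,\mu}\big)\subset\overline\cB^{\,\mu}.
\end{equation}
The first inclusion holds because $D$ is a $\Pu$-linear derivation. The second needs an argument, since $Q$ is not $\Pu$-linear. We have $Q(D-\mu)=(D-\mu)Q-\mu'\theta$, and multiplication by $\mu'\theta$ commutes with $D-\mu$. By induction,
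\[
(D-\mu)^{s+1}Q=Q(D-\mu)^{s+1}+(s+1)\,\mu'\theta\,(D-\mu)^s.
\]
If $(D-\mu)^sb=0$, it follows that $(D-\mu)^{s+1}Qb=0$. This proves \eqref{eq:grading}.

Let $\kappa(\mu)\in\C$ be the coefficient of $z^1$ in $\mu\in\Pu$. Define a $\Pu$-linear operator $\Delta$ of degree $0$ on $\overline\cB$ by
\[
\Delta b=\kappa(\mu)\,b\qquad\text{for }b\in\overline\cB^{\,\mu}.
\]
By \eqref{eq:grading}, $\Delta$ is a derivation because $\kappa$ is additive, and it commutes with $Q$ because the values of $\kappa$ are constants.

An element $g$ of the Galois group of $\Pu$ over $\C((z))$ multiplies each $z^{1/e}$ by an $e$-th root of unity, so $\kappa(g\mu)=\kappa(\mu)$. It acts on $\overline\cB$, commutes with $D$, and sends $\overline\cB^{\,\mu}$ to $\overline\cB^{\,g\mu}$. Hence $\Delta$ commutes with the Galois action and preserves the invariant subalgebra $\cB[1/z]$.

The finitely many elements $\Delta y_i$ and $\Delta\xi_\alpha$ thus lie in $\cE[1/z]$, and
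\[
\sum_i(\Delta y_i)\,\partial_i+\sum_\alpha(\Delta\xi_\alpha)\,\frac{\partial}{\partial\xi_\alpha}
\]
is an element of $\fX_0[1/z]$ that agrees with $\Delta$ on $\cB[1/z]$. We denote it by $\Delta$ as well. Its commutator with $Q$ vanishes on $\cB$, in particular on $z$, the $y_i$ and the $\xi_\alpha$. This commutator is therefore zero, and $\Delta$ is a meromorphic symmetry.

To compute its symbol, put $w=zy_1+y_2$. Then
\[
Xw=(1+z)\,w,\qquad Xy_j=y_j\quad(j\geq2).
\]
Since $\kappa(1+z)=1$ and $\kappa(1)=0$, we get $\Delta w=w$ and $\Delta y_j=0$ for $j\geq2$. Together with $\Delta z=0$, this gives $\Delta y_1=w/z=y_1+y_2/z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:optimal} about optimality}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
By Lemma \ref{lem:Fn} and (D2), $\cF_n$ is a singular foliation whose analytic stalk at the origin has a free resolution with at most $n-1$ terms. Lemma \ref{lem:truncate} makes this resolution a Lie $(n-1)$-algebroid. It is universal near the origin by coherence, and also in the smooth setting by flatness. This proves item 1.

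For item 2, suppose that a formal Lie $k$-algebroid with $k\leq n-2$, that is $k<c$, induces $\cF_n$. Propositions \ref{prop:nopole} and \ref{prop:pole} together give
\begin{equation}\label{eq:absurd}
\big(y_1+y_2/z\big)\partial_1\in T+\cF[1/z].
\end{equation}
For $v\in T[1/z]$, define
\[
\tau(v)=\left.\frac{\partial}{\partial y_2}\Big(v(y_1)-v(y_2)\Big)\right|_{y=0}\ \in\ \C((z)).
\]
The map $\tau$ vanishes on every multiple of $y_i\partial_z$ and of $y_iy_j\partial_l$. It also vanishes on every multiple of $X$, because $X(y_1)-X(y_2)=(1+z)y_1$. Hence $\tau$ vanishes on $\cF[1/z]$, and it maps $T+\cF[1/z]$ into $\C[[z]]$. But its value on the vector field in \eqref{eq:absurd} is $1/z$, a contradiction.
\end{proof}

\end{document}
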